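\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{remark}{\sc Remark}

\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\dist{\operatorname{dist}}
\def\Op{{\Omega^+}}
\def\Om{{\Omega^-}}
\def\Sp{{\Omega_*^+}}
\def\Sm{{\Omega_*^-}}
\def\mL{{\mathcal L}}
\def\mT{{\mathcal T}}
\def\mB{{\mathcal B}}
\def\mH{{\mathcal H}}
\def\mS{{\mathcal S}}
\def\mD{{\mathcal D}}
\def\hQ{{\widehat Q}}

\begin{document}
\title[Stability of vortex rings with surface tension]
{On the nonlinear stability of vortex rings with surface tension in the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The short-time theory of vortex sheets with surface tension is due to Ambrose \cite{Am} and Ambrose \& Masmoudi \cite{AM} for irrotational flows, and to Cheng, Coutand \& Shkoller \cite{CCS} and Shatah \& Zeng \cite{SZ1,SZ2} for flows with vorticity. In these works surface tension suppresses the Kelvin-Helmholtz instability at small scales. They do not say whether it can keep a 3D vortex sheet coherent for long times, and in 2D Coutand \cite{Co} has shown that solutions can break down. The natural test cases are the steady drops of Meyer, Niebel \& Seis \cite{MNS} and, above all, the steady vortex rings of Meyer \& Seis \cite{MS} (see also \cite{HS}), which model bubble rings in water.

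The question of the stability of a vortex ring goes back to Kelvin \cite{Ke}. The linearized problem for a hollow ring was studied by Pocklington \cite{Po}, and the effect of surface tension by Ponstein \cite{Pon} and Pedley \cite{Pe}. The nonlinear theorems for a single fluid, such as those of Choi \cite{Ch}, Cao, Lai, Qin, Zhan \& Zou \cite{Cao} and Guo, Jeong \& Zhao \cite{GJZ}, require the perturbation to be axisymmetric. There are good reasons for this: thin rings are predicted to be unstable to azimuthal waves \cite{WT,FH}, and Arnold's energy criterion fails in 3D \cite{Ro}. Stability without symmetry has been studied in other models, such as the filament equation \cite{AH} and the Gross-Pitaevskii equation \cite{CM}, but to our knowledge it has not been proved for any vortex ring of the Euler equations. We prove it here for thin rings with surface tension, in an explicit range of Weber numbers whose lower endpoint is sharp.

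Let a bounded open set $\Op(t)\subset\bbR^3$, the core, be filled by a fluid of density $\rho^+>0$, and let the complement $\Om(t)$ of its closure be filled by an ambient fluid of density $\rho^->0$. Write $\Gamma(t)$ for the interface, $n$ for its unit normal pointing out of the core, and $H$ for the sum of its principal curvatures. The motion is governed by
\begin{subequations}\label{Euler}
\begin{alignat}{2}
\rho^\pm(u^\pm_t+\nabla_{u^\pm}u^\pm)+\nabla p^\pm&=0 &&\qquad\text{in }\Omega^\pm(t)\,,\\
\div u^\pm&=0 &&\qquad\text{in }\Omega^\pm(t)\,,\\
p^+-p^-&=\sigma H &&\qquad\text{on }\Gamma(t)\,,\\
u^+\cdot n&=u^-\cdot n &&\qquad\text{on }\Gamma(t)\,,
\end{alignat}
\end{subequations}
where $\sigma>0$ and $u^\pm\cdot n$ is the normal velocity of $\Gamma(t)$. A solution $v(t)=(\Op(t),u(t))$ is \emph{classical} on $[0,T)$ if the interface is $C^2$ in space-time, $u^\pm$ and $p^\pm$ are $C^1$ up to the interface, $\nabla u^\pm$ is bounded on compact time intervals, and $u\in C([0,T);L^2(\bbR^3))$. We consider flows such that, for some $\kappa>0$,
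\begin{equation}\label{circ}
\oint_\gamma u^-\cdot dx\in\kappa\bbZ\quad\text{for every closed curve }\gamma\subset\Om\,.
\end{equation}
By Kelvin's theorem, this property persists in time. When the core is a solid torus, it says that the ambient flow is irrotational, with circulation $\kappa$ round the core. The vorticity in the core and the strength of the sheet are unrestricted.

A ring of core radius $a_0$ and circulation $\kappa_0$ has the Weber number
$$
\mu=\frac{\rho^-\kappa_0^2}{4\pi^2a_0\,\sigma}\,.
$$
We choose units in which $\rho^-=a_0=1$ and $\kappa_0=2\pi$, so that $\sigma=1/\mu$. Let $e=(0,0,1)$. The main theorem of \cite{MS}, with zero interior circulation, gives the following for each fixed $\mu\in(0,3)$. (The Weber number of \cite{MS} is $4\pi^2\mu$, and the values excluded there are $\mu=3,4,\dots$.)

\smallskip\noindent
\emph{For all large $R$, there are a speed $c$ and a smooth, axisymmetric, swirl-free pair $v_*=(\Sp,u_*)$ whose translation with velocity $ce$ solves \eqref{Euler}. The core $\Sp$ is a solid torus. The boundary of its cross-section, in polar coordinates about the point $(r,x_3)=(R,0)$, is a graph which tends to the unit circle in every $C^k$ as $R\to\infty$. In the core $u_*=ce$, and outside the core $u_*$ is irrotational, vanishes at infinity, and has circulation $2\pi$.}
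\smallskip

Since the core moves rigidly, $\rho^+$ plays no role in this construction. We call $v_*$ the ring of radius $R$. We measure perturbations by
$$
\dist(v,v_*)=\|u-u_*\|_{L^2(\bbR^3)}+|\Op\triangle\Sp|+\big||\Gamma|-|\partial\Sp|\big|\,,
$$
where $|\cdot|$ denotes volume or area, and we let $\mD(v)$ be the infimum of $\dist(v',v_*)$ over all translates $v'$ of $v$.

\begin{theorem}[Main result]\label{main}
Let $\rho^+>0$ and $1<\mu<3$, and let $v_*$ be the ring of radius $R$, with $R$ sufficiently large. There exist $\eta_0,C>0$ with the following property. If $v(t)$ is a classical solution of \eqref{Euler} on $[0,T)$, $0<T\le\infty$, whose initial data satisfy \eqref{circ} and
$$
\eta:=\dist(v(0),v_*)+|\kappa-2\pi|\le\eta_0\,,
$$
then $\mD(v(t))\le C\eta^{1/4}$ for all $t\in[0,T)$.
\end{theorem}

No symmetry is imposed, and no bound is assumed on the curvature of the interface or on any derivative of the velocity, at $t=0$ or later. Below $\mu=1$, the circulation is too weak to prevent the Rayleigh-Plateau instability, as the linear theory of \cite{Pon,Pe} predicts.

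\begin{theorem}\label{unstable}
Let $\rho^+>0$ and $0<\mu<1$, and let $v_*$ be the ring of radius $R$, with $R$ sufficiently large. There exist $\eta_0,C>0$ and smooth initial data $v_\epsilon$, satisfying \eqref{circ} with $\kappa=2\pi$ and tending smoothly to $v_*$ as $\epsilon\to0$, such that by the time $C|\log\epsilon|$ the smooth solution with data $v_\epsilon$ has either ceased to exist or reached $\mD(v(t))\ge\eta_0$.
\end{theorem}

\begin{remark}
We do not prove that perturbed solutions stay smooth forever. Theorem \ref{main} holds throughout their lifespan, with constants independent of it, so a singularity could form only on a flow which is still close to the ring. Vorticity in the ambient fluid is not allowed, and we do not decide the cases $\mu=1$ and $\mu\ge3$. At $\mu=3$ the energy of the elliptical deformation of the core changes sign; this is the first bifurcation point of the planar bubbles of Wegmann \& Crowdy \cite{WC}.
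\end{remark}

We follow Benjamin's idea \cite{Be} of using energy and impulse, and the general scheme of Grillakis, Shatah \& Strauss \cite{GSS}. For free surfaces this scheme has given stability conditional on an a priori bound in a stronger norm \cite{Mi,Bu,VWW}, because the energy cannot prevent the surface from folding or from growing thin fingers. Our main step, Theorem \ref{criterion}, removes that condition for compact interfaces in 3D: a travelling wave with a rigid core and a positive second variation is stable among interfaces of arbitrary shape and topology.

Results which pass from the second variation to local minimality are known for nonlocal isoperimetric problems \cite{AFM} and for the planar Mumford-Shah functional \cite{BM}, where they rest on regularity theory for minimizers. We use no such theory. We measure the interface by a tilt excess, as in Jerrard \& Smets \cite{JS} and Fischer \& Hensel \cite{FiHe}; we truncate the potential, in the spirit of De Giorgi, Carriero \& Leaci \cite{DCL}; and we linearize by compactness.

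Section \ref{sec::notation} introduces the relative energy and the second variation. Sections \ref{sec::interface} and \ref{sec::trace} estimate the interface and the trace of the potential in terms of the relative energy alone. In Section \ref{sec::limit} we expand the conserved quantities and pass to the limit, and in Section \ref{sec::stability} we deduce the stability criterion. Section \ref{sec::ring} verifies the criterion for thin rings, which proves Theorem \ref{main}. Theorem \ref{unstable} is proved in Section \ref{sec::instability}.

\section{Notation}\label{sec::notation}
\subsection{States and conserved quantities}
A \emph{state} is a pair $v=(\Op,u)$ such that
\begin{itemize}
\item $\Op$ is a bounded open set with $C^2$ boundary $\Gamma$, and $u$ is $C^1$ up to $\Gamma$ on each side;
\item \eqref{circ} holds with $\kappa=2\pi$;
\item outside some ball $u=\nabla\Phi$, with $\Phi=O(|x|^{-2})$ and $\nabla\Phi=O(|x|^{-3})$.
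\end{itemize}
We do not require $\div u=0$. For each state there is a map $U:\overline{\Om}\to{\mathbb C}$ with $|U|=1$, $\nabla U=iuU$, and $U=e^{i\Phi}$ near infinity. We write $\chi$ for the indicator function of $\Op$ and $\rho=\rho^+\chi+1-\chi$. The energy and the impulse are
$$
E(v)=\frac12\int\rho|u|^2dx+\sigma|\Gamma|\,,\qquad
P(v)=\int_{B_L}\rho u_3\,dx-\int_{\partial B_L}\Phi N_3\,dS\,,
$$
where $N$ is the outer normal of the ball $B_L$. By the divergence theorem, $P$ is independent of $L$ for large $L$, and it is invariant under translations.

For a classical solution satisfying \eqref{circ}, the potential near infinity is harmonic, with finite energy and no flux. It therefore has the decay stated above, and $\Phi_t=O(|x|^{-2})$. In that region $p^-=-\Phi_t-\frac12|u|^2$, up to a function of time. The usual computation shows that $|\Op|$ and $E$ are conserved. Since $\int_\Gamma Hn\,dS=0$, the balance of momentum in $B_L$ gives
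$$
\frac{dP}{dt}=\int_{\partial B_L}\Big(\frac12|u|^2N_3-u_3\,u\cdot N\Big)dS=O(L^{-4})\,,
$$
so $P$ is conserved as well.

\subsection{Travelling waves}
Until the end of Section \ref{sec::stability}, $v_*$ is any smooth state with connected interface $\Sigma$ such that $u_*=ce$ in $\Sp$, and such that $w=u_*-ce$ satisfies, for some constant $\beta$,
\begin{equation}\label{steady}
\div w=0\ \text{ in }\Sm\,,\qquad w\cdot\nu=0\ \text{ and }\ \tfrac12|w|^2=\sigma H+\beta\ \text{ on }\Sigma\,.
\end{equation}
Here $\nu$ is the normal of $\Sigma$. By Bernoulli's law, \eqref{steady} says that the translation of $v_*$ with velocity $ce$ solves \eqref{Euler}. The rings are examples. Constants $C$ may depend on $v_*$, $\rho^+$ and $\sigma$. We shall use the conserved quantity
$$
\mL(v)=E(v)-cP(v)+\Big(\beta-\frac{1-\rho^+}2c^2\Big)|\Op|\,.
$$

Let $d$ be the signed distance to $\Sigma$, positive in $\Sm$, let $\bar d=\min(|d|,1)$, and let $\Pi=\nabla^2d|_\Sigma$ be the second fundamental form. Since $\curl w=0$ and $w$ is tangent to $\Sigma$,
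\begin{equation}\label{gradw}
\nabla_ww=\nabla\tfrac12|w|^2=\sigma\nabla_\Sigma H-\Pi(w,w)\,\nu\qquad\text{on }\Sigma\,.
\end{equation}
Fix $s_0\in(0,\frac13]$ so that $(y,s)\mapsto y+s\nu(y)$ is a diffeomorphism from $\Sigma\times[-3s_0,3s_0]$ onto $\{|d|\le3s_0\}$, and call its Jacobian $J$. Choose $\zeta\in C_c^\infty(-2s_0,2s_0)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-s_0,s_0]$, and put
$$
\xi=\zeta(d)\nabla d\,.
$$
Extend $U_*$ smoothly, with $|U_*|=1$, to $\{d>-3s_0\}$. Choose a smooth vector field $W$ on $\bbR^3$ with
$$
W=\operatorname{Im}(\overline{U_*}\nabla U_*)-ce\qquad\text{on }\{d\ge-2s_0\}\,.
$$
Thus $W=w$ in $\Sm$. For a ring we take $U_*$ and $W$ axisymmetric.

\subsection{The relative energy}
Given a state $v$, we set $z=u-ce-W$ in $\Om$ and
$$
\mT=\int_\Gamma(1-\xi\cdot n)\,dS\,,\qquad \mB=\int|\chi-\chi_*|\,\bar d\,dx\,.
$$
We define $\delta=\delta(v)\ge0$ by
\begin{equation}\label{delta}
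\delta^2=\int_\Op|u-ce|^2dx+\int_\Om|z|^2dx+\mT+\mB\,.
\end{equation}
It vanishes only if $v=v_*$. By the divergence theorem,
\begin{equation}\label{area}
|\Gamma|-|\Sigma|=\mT+\int(\chi-\chi_*)\div\xi\,dx\,.
\end{equation}
In Sections \ref{sec::interface}--\ref{sec::limit}, $\delta$ is positive and smaller than a fixed constant.

\subsection{The second variation}
Let $\mH$ be the space of pairs $(h,\varphi)$ with $h\in H^1(\Sigma)$, $\varphi\in L^6(\Sm)$ and $\nabla\varphi\in L^2(\Sm)$. With $q=\Pi(w,w)-\sigma|\Pi|^2$, define
\begin{align*}
Q(h,\varphi)&=\frac12\int_\Sm|\nabla\varphi|^2dx+\int_\Sigma\varphi\div_\Sigma(hw)\,dS+\frac12\int_\Sigma\big(\sigma|\nabla_\Sigma h|^2+qh^2\big)dS\,,\\
\ell(h,\varphi)&=\int_\Sigma(hw_3+\varphi\nu_3)\,dS\,,\qquad\qquad
\hQ=Q+\frac{\ell^2}{2\rho^+|\Sp|}\,.
\end{align*}
We write $Q(\cdot\,,\cdot)$ also for the associated symmetric bilinear form on $\mH$. The \emph{translation modes} are the pairs $(a\cdot\nu,-a\cdot u_*)$ with $a\in\bbR^3$.

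\section{Estimates for the interface}\label{sec::interface}
We use the standard Sobolev and compactness theorems for functions of bounded variation (see \cite{AFP}).

\begin{lemma}\label{tilt}
We have $|\Gamma|\le C$ and
\begin{equation}\label{tiltest}
\int_\Gamma\big(|n-\xi|^2+\bar d^{\,2}\big)dS\le C\delta^2\,,\qquad
\int_{\{|d|\ge s_0\}}|\chi-\chi_*|\,dx\le C\delta^3\,.
\end{equation}
In particular $|\Gamma\setminus\Gamma'|\le C\delta^2$, where $\Gamma'=\{x\in\Gamma:|d|<s_0,\ n\cdot\nabla d\ge\frac12\}$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{area}. Since $|\xi|\le1$, we have $|n-\xi|^2\le2(1-\xi\cdot n)$. Moreover
$$
\int_\Gamma\bar d^{\,2}dS\le\mT+\int_\Gamma d^2\xi\cdot n\,dS=\mT+\int(\chi-\chi_*)\div(d^2\xi)\,dx\le\mT+C\mB\,.
$$
Now multiply $|\chi-\chi_*|$ by a cut-off function which vanishes for $|d|\le s_0/2$ and equals $1$ for $|d|\ge s_0$. The product has total variation at most $|\Gamma\cap\{|d|\ge s_0/2\}|+C\mB\le C\delta^2$. The Sobolev inequality in $L^{3/2}(\bbR^3)$ gives the volume estimate.
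\end{proof}

The interface need not be a graph over $\Sigma$. In place of a height function we use the two moments
$$
\bar h(y)=\int(\chi-\chi_*)(y+s\nu)\,\zeta(s)\,ds\,,\qquad
\bar b(y)=\int(\chi-\chi_*)(y+s\nu)\,s\,\zeta(s)\,ds\,.
$$
The integrand of $\bar b$ is nonnegative.

\begin{lemma}\label{height}
We have $\|\bar h\|_{BV(\Sigma)}+\|\bar h\|_{L^4(\Sigma)}+|\Op\triangle\Sp|\le C\delta$. If $\psi$ is bounded and Lipschitz, then
\begin{equation}\label{first}
\int(\chi-\chi_*)\psi\,dx=\int_\Sigma\bar h\,\psi\,dS+O(\delta^2)\,.
\end{equation}
If, in addition, $\psi$ is smooth near $\Sigma$ and vanishes on $\Sigma$, then
\begin{equation}\label{second}
\int(\chi-\chi_*)\psi\,dx=\frac12\int_\Sigma\bar h^2\,\partial_\nu\psi\,dS+O(\delta^3)\,.
\end{equation}
Finally, for each fixed smooth tangent field $Z$ on $\Sigma$,
\begin{equation}\label{lsc}
\Big|\int_\Sigma\bar h\div_\Sigma Z\,dS\Big|\le(2\mT)^{1/2}\big(\|Z\|_{L^2(\Sigma)}+o(1)\big)\qquad\text{as }\delta\to0\,.\end{equation}
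\end{lemma}
\begin{proof}
Extend $Z$ by $\tilde Z(y+s\nu)=\zeta(s)J^{-1}(I+s\Pi)Z(y)$. Then $\tilde Z\cdot\nabla d=0$ and $\div\tilde Z=\zeta J^{-1}\div_\Sigma Z$. The divergence theorem yields
\begin{equation}\label{piola}
\begin{split}
\int_\Sigma\bar h\div_\Sigma Z\,dS&=\int_\Gamma\tilde Z\cdot(n-\xi)\,dS\,,\\
\int_\Sigma\bar b\div_\Sigma Z\,dS&=\int_\Gamma d\,\tilde Z\cdot(n-\xi)\,dS\,.
\end{split}
\end{equation}
For any $a\in C^1_c(\bbR^3)$,
\begin{equation}\label{measure}
\int_\Gamma a\,dS=\int_\Op\div(a\xi)\,dx+O(\mT)=\int_\Sigma a\,dS+O(\delta^2+|\Op\triangle\Sp|)\,.
\end{equation}
By \eqref{piola} and \eqref{tiltest}, the total variations of $\bar h$ and $\bar b$ are at most $C\delta$ and $C\delta^2$. Also $\|\bar b\|_{L^1}\le C\mB$. Since $\Sigma$ is two-dimensional, $BV(\Sigma)\subset L^2(\Sigma)$, and hence
$$
\|\bar b\|_{L^2(\Sigma)}\le C\delta^2\,.
$$
On each normal line, $\int|\chi-\chi_*|\zeta\,ds\le2\lambda+\bar b/\lambda$ for every $\lambda>0$, so this integral is at most $(8\bar b)^{1/2}$. Together with \eqref{tiltest}, this proves the first assertion. Then \eqref{lsc} follows from \eqref{piola} and \eqref{measure}. The error in \eqref{first} is bounded by $C\mB$.

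Call $y\in\Sigma$ good if the segment $\{y+s\nu:|s|<2s_0\}$ meets $\Gamma$ exactly once, and does so at a point of $\Gamma'$. The segments which meet $\Gamma\setminus\Gamma'$ correspond to a set of $y$ of area at most $C\delta^2$. Any other segment leaves $\Op$ transversally at each crossing, so it crosses at most once. If it does not cross at all, then $\bar b(y)\ge1/C$, and this also happens on a set of area at most $C\delta^2$. By the Cauchy-Schwarz inequality, the integral of $\bar b$ over the points which are not good is therefore at most $C\delta^3$.

At a good point, $\bar h$ is the height of the crossing and $\bar b=\bar h^2/2$. Everywhere $\bar h^2\le8\bar b$. Using \eqref{tiltest} once more, we conclude that
$$
\|\bar b-\tfrac12\bar h^2\|_{L^1(\Sigma)}\le C\delta^3\,,\qquad
\int|\chi-\chi_*|\,\bar d^{\,2}dx\le C\|\bar h\|_{L^3}^3+C\delta^3\le C\delta^3\,.
$$
Since $\psi J=s\,\partial_\nu\psi+O(s^2)$, these two bounds imply \eqref{second}.
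\end{proof}

The field $u-u_*$ equals $u-ce$ in $\Op\cap\Sp$ and $z$ in $\Om\cap\Sm$. In $\Op\setminus\Sp$ and in $\Om\setminus\Sm$ it differs from $u-ce$ and from $z$, respectively, by $\pm W$. By \eqref{area} and Lemma \ref{height}, when either side is small we thus have
\begin{equation}\label{compare}
\delta(v)^2\le C\dist(v,v_*)\,,\qquad\dist(v,v_*)\le C\delta(v)^{1/2}\,.
\end{equation}

\section{Trace theorems for the potential}\label{sec::trace}
The perturbation $z$ need not be the gradient of a single-valued function, and $\Om$ need not satisfy a uniform trace or Poincar\'e inequality. We work instead with the bounded function $V=U\overline{U_*}$, which satisfies $\nabla V=izV$ in $\Om\cap\{d\ge-2s_0\}$. Let $\zeta_1$ be smooth, with values in $[0,1]$, equal to $0$ on $(-\infty,-2s_0]$ and to $1$ on $[-s_0,\infty)$. Put
$$
f=\delta^{-1}\zeta_1(d)(V-1)\ \text{ in }\Om\,,\qquad f=0\ \text{ in }\Op\,.
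$$
Traces on $\Gamma$ are taken from $\Om$. We have $|f|\le2/\delta$, $f=O(|x|^{-2})$ at infinity, and, by \eqref{tiltest}, $\|\nabla f\|_{L^2(\Om)}\le C$.

\begin{lemma}\label{trace}
We have
$$
\int_\Gamma|f|^2dS+\int_{\bbR^3}\min(|f|^3,|f|^6)\,dx\le C\,.
$$
\end{lemma}
\begin{proof}
Let $\omega=\min(|f|^2,|f|^4)$. In $\Om$ we have $|\nabla\omega|\le4\omega^{3/4}|\nabla f|$. Let ${\mathcal O}$ be either $\bbR^3$ or the fixed smooth, connected, exterior domain $\{d>s_0\}$, and let $I_{\mathcal O}=\int_{\mathcal O}\omega^{3/2}dx$, which is finite. The Sobolev inequality for $BV$ functions on ${\mathcal O}$ which decay at infinity gives
\begin{equation}\label{sob}
I_{\mathcal O}^{2/3}\le CI_{\mathcal O}^{1/2}+C\int_{\Gamma\cap{\mathcal O}}|f|^2dS\,.
\end{equation}
For ${\mathcal O}=\{d>s_0\}$, the last integral is at most $4\delta^{-2}|\Gamma\setminus\Gamma'|\le C$. Hence $I_{\mathcal O}\le C$, and $f$ is bounded in $L^2(\{s_0<d<3s_0\})$.

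Next choose $0\le\psi\in C_c^\infty(-3s_0,3s_0)$ equal to $e^{Ks}$ on $[-2s_0,2s_0]$, where $K$ is so large that $\div(\psi(d)\nabla d)\ge1$ for $|d|\le2s_0$. Since $f=0$ for $d\le-2s_0$,
\begin{align*}
\int_\Gamma|f|^2\psi(d)\nabla d\cdot n\,dS&=-\int_\Om\div\big(|f|^2\psi(d)\nabla d\big)\,dx\\
&\le-\int_{\{|d|<2s_0\}}|f|^2dx+C\int_{\Om\cap\{|d|<3s_0\}}|f||\nabla f|\,dx+C\,.
\end{align*}
By Young's inequality the right-hand side is at most $C$. On $\Gamma'$ the weight $\psi(d)\nabla d\cdot n$ is at least $1/C$, while $\int_{\Gamma\setminus\Gamma'}|f|^2dS\le C$ as before. Thus $\int_\Gamma|f|^2dS\le C$, and we may now use \eqref{sob} with ${\mathcal O}=\bbR^3$.
\end{proof}

We now define a single-valued, truncated potential. Let $\vartheta$ be the odd $2\pi$-periodic function which equals $\min(s,\delta^{1/4},\pi-s)$ for $s\in[0,\pi]$, and set
$$
g=\zeta_1(d)\,\vartheta(\arg V)\ \text{ in }\Om\,,\qquad g=0\ \text{ in }\Op\,.
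$$
The function $g$ is Lipschitz in $\Om$, and $g=\Phi-\Phi_*$ near infinity.

\begin{lemma}\label{trunc}
We have $|g|\le\min(\delta^{1/4},2\delta|f|)$ and
$$
\|g\|_{L^2(\Gamma)}+\|\nabla g\|_{L^2(\Om)}\le C\delta\,,\qquad \|z-\nabla g\|_{L^1(\Om)}\le C\delta^{17/8}\,.
$$
\end{lemma}
\begin{proof}
The pointwise bound is clear, and with Lemma \ref{trace} it gives the bound on $\Gamma$. We have $\nabla g=z$ in $\Om$, except on the set where $d<-s_0$ or $|\arg V|>\delta^{1/4}$. The part of this set in $\{d<-s_0\}$ has volume at most $C\delta^3$. On the other part $|f|\ge\delta^{-3/4}/2$, so by Lemma \ref{trace} its volume is at most $C\delta^{9/4}$. On the whole set $|\nabla g|\le|z|+C$. The remaining bounds follow from $\|z\|_{L^2(\Om)}\le\delta$ and the Cauchy-Schwarz inequality.
\end{proof}

\section{The limit of small relative energy}\label{sec::limit}
Let $G=\sigma\div\xi+\beta-\frac12|W|^2$. By \eqref{steady} and \eqref{gradw},
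$$
G=0\quad\text{and}\quad\partial_\nu G=q\qquad\text{on }\Sigma\,.
$$

\begin{lemma}\label{expand}
Up to errors $O(\delta^{17/8})$,
\begin{align}
\mL(v)-\mL(v_*)&=\frac{\rho^+}2\int_\Op|u-ce|^2dx+\frac12\int_\Om|z|^2dx+\sigma\mT\label{Lexp}\\
&\qquad+\int(\chi-\chi_*)G\,dx-\int_\Gamma g\,W\cdot n\,dS\,,\nonumber\\
P(v)-P(v_*)&=\rho^+\!\int_\Op(u_3-c)\,dx-\int_\Gamma g\,n_3\,dS\label{Pexp}\\
&\qquad+\int(\chi-\chi_*)\big((\rho^+-1)c-W_3\big)dx\,.\nonumber
\end{align}
Consequently,
\begin{equation}\label{upper}
|\mL(v)-\mL(v_*)|\le C\delta^2\,,\qquad|P(v)-P(v_*)|+\big||\Op|-|\Sp|\big|\le C\delta\,.
\end{equation}
\end{lemma}
\begin{proof}
Write $\frac12|u|^2-cu_3=\frac12|u-ce|^2-\frac12c^2$ in each phase, and use \eqref{area}. This gives the exact identity \eqref{Lexp} with its last term replaced by
$$
\lim_{L\to\infty}\Big[\int_{\Om\cap B_L}W\cdot z\,dx+c\int_{\partial B_L}gN_3\,dS\Big]\,.
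$$
By Lemma \ref{trunc}, we may replace $z$ by $\nabla g$ here. After an integration by parts the expression becomes
$$
-\int_\Gamma g\,W\cdot n\,dS-\int_\Om g\div W\,dx+\lim_{L\to\infty}\int_{\partial B_L}g\,u_*\cdot N\,dS\,.
$$
The last limit is zero. Since $\div W=0$ in $\Sm$ and $|\div W|\le C\bar d$, the middle term is at most $C\delta^{1/4}\mB$. This proves \eqref{Lexp}. The proof of \eqref{Pexp} is the same, using
$$
\int_{\Om\cap B_L}\partial_3g\,dx-\int_{\partial B_L}gN_3\,dS=-\int_\Gamma g\,n_3\,dS\,.
$$
Since $W\cdot\xi=0$ on $\Sigma$, we have $|W\cdot n|\le C(|n-\xi|+\bar d)$ on $\Gamma$, and hence
\begin{equation}\label{Wn}
\|W\cdot n\|_{L^2(\Gamma)}\le C\delta\,.
\end{equation}
Now \eqref{upper} follows from Lemmas \ref{height} and \ref{trunc} and from $|G|\le C\bar d$.
\end{proof}

\begin{proposition}\label{limit}
Let $v_j$ be states with $0<\delta_j=\delta(v_j)\to0$. There are a subsequence and a pair $(h,\varphi)\in\mH$ such that
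\begin{equation}\label{conv}
\frac1{\delta_j}\int(\chi_j-\chi_*)\psi\,dx\to\int_\Sigma h\psi\,dS\,,\qquad
\frac{1-\chi_j}{\delta_j}\,z_j\rightharpoonup(1-\chi_*)\nabla\varphi\ \text{ in }L^2\,,
\end{equation}
for every bounded Lipschitz $\psi$. Suppose in addition that
\begin{equation}\label{hyp}
\mL(v_j)-\mL(v_*)\le o(\delta_j^2)\,,\qquad|P(v_j)-P(v_*)|+\big||\Omega_j^+|-|\Sp|\big|=o(\delta_j)\,.
\end{equation}
Then $(h,\varphi)\neq0$, $\int_\Sigma h\,dS=0$, and $\hQ(h,\varphi)\le0$.
\end{proposition}
\begin{proof}
We drop the index $j$ and pass to subsequences freely.

\smallskip\noindent\emph{Step 1: the interface.} By Lemma \ref{height}, $\bar h/\delta$ is bounded in $BV\cap L^4$, so it converges in $L^2(\Sigma)$ to some $h$. The first part of \eqref{conv} follows from \eqref{first}. By \eqref{lsc} and \eqref{second}, $h\in H^1(\Sigma)$ and
\begin{equation}\label{step1}
\begin{gathered}
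\frac12\int_\Sigma|\nabla_\Sigma h|^2dS\le\liminf\frac{\mT}{\delta^2}\,,\qquad
\frac{\mB}{\delta^2}\to\frac12\int_\Sigma h^2dS\,,\\
\frac1{\delta^2}\int(\chi-\chi_*)G\,dx\to\frac12\int_\Sigma qh^2dS\,.
\end{gathered}
\end{equation}

\noindent\emph{Step 2: the potential.} By Lemmas \ref{trace} and \ref{trunc}, $g/\delta$ is bounded in $BV\cap L^3$ on every ball. So it converges in $L^2_{\rm loc}(\bbR^3)$ to a function $\varphi$, which vanishes in $\Sp$ and satisfies $\int\min(|\varphi|^3,|\varphi|^6)\,dx<\infty$. In a compact subset of $\Sm$ the area of $\Gamma$ is $O(\delta^2)$, so the jump part of the derivative of $g/\delta$ has mass $O(\delta^{5/4})$ there. By Lemma \ref{trunc}, $\nabla\varphi$ is then the weak $L^2$ limit of $(1-\chi)z/\delta$ in $\Sm$. That limit vanishes in $\Sp$ because $|\Om\cap\Sp|\to0$. By the Sobolev inequality, $\varphi$ differs from an $L^6$ function by a constant, and the integrability of $\varphi$ forces this constant to be zero. Thus $(h,\varphi)\in\mH$, and \eqref{conv} is proved.

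\smallskip\noindent\emph{Step 3: the integrals over $\Gamma$.} We claim that
\begin{equation}\label{step3}
\frac1{\delta^2}\int_\Gamma g\,W\cdot n\,dS\to-\int_\Sigma\varphi\div_\Sigma(hw)\,dS\,,\qquad
\frac1\delta\int_\Gamma g\,n_3\,dS\to\int_\Sigma\varphi\nu_3\,dS\,.
\end{equation}
Let ${\mathcal N}=\{0<d<2s_0\}$, and choose $\tilde\varphi\in C_c^\infty(\bbR^3)$ with $\|\varphi-\tilde\varphi\|_{H^1({\mathcal N})}\le\epsilon\le1$. Put $\varrho=g/\delta-\tilde\varphi$ in $\Om$. Splitting $1=\xi\cdot n+(1-\xi\cdot n)$, we find
$$
\int_\Gamma\varrho^2dS\le\int_\Om|\div(\varrho^2\xi)|\,dx+\big(\delta^{-3/4}+\|\tilde\varphi\|_\infty\big)^2\,\mT\,.
$$
The last term tends to zero, since $\mT\le\delta^2$; this is the purpose of the truncation. In $L^2(\Om\cap\{|d|<2s_0\})$, the norm of $\varrho$ tends to $\|\varphi-\tilde\varphi\|_{L^2({\mathcal N})}$, and the upper limit of the norm of $\nabla\varrho$ is bounded independently of $\epsilon$. Hence $\limsup\int_\Gamma\varrho^2dS\le C\epsilon$.

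By \eqref{Wn}, we may therefore replace $g/\delta$ by $\tilde\varphi$ in \eqref{step3}, with errors $O(\epsilon^{1/2})$. As $W\cdot\nu$ and $\div W$ vanish on $\Sigma$,
$$
\frac1\delta\int_\Gamma\tilde\varphi\,W\cdot n\,dS=\frac1\delta\int(\chi-\chi_*)\div(\tilde\varphi W)\,dx\to\int_\Sigma h\,w\cdot\nabla\tilde\varphi\,dS=-\int_\Sigma\tilde\varphi\div_\Sigma(hw)\,dS\,.
$$
Also $\int_\Gamma\tilde\varphi n_3\,dS=\int\chi\,\partial_3\tilde\varphi\,dx\to\int_\Sigma\tilde\varphi\nu_3\,dS$. Letting $\epsilon\to0$ and using the trace theorem on $\Sigma$ proves \eqref{step3}.

\smallskip\noindent\emph{Step 4: conclusion.} Assume \eqref{hyp}. The condition on the volume gives $\int_\Sigma h\,dS=0$. Then \eqref{Pexp} and \eqref{step3} show that $\delta^{-1}\rho^+\int_\Op(u_3-c)\,dx\to\ell(h,\varphi)$. By the Cauchy-Schwarz inequality,
$$
\liminf\frac{\rho^+}{2\delta^2}\int_\Op|u-ce|^2dx\ge\frac{\ell(h,\varphi)^2}{2\rho^+|\Sp|}\,.
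$$
Divide \eqref{Lexp} by $\delta^2$ and use \eqref{conv}, \eqref{step1} and \eqref{step3}. We obtain $\hQ(h,\varphi)\le0$.

If $(h,\varphi)$ were zero, the last two terms of \eqref{Lexp} and the quantity $\mB$ would be $o(\delta^2)$. By \eqref{hyp}, the first three terms of \eqref{Lexp} would then be $o(\delta^2)$ too. This contradicts \eqref{delta}.
\end{proof}

\section{Nonlinear stability of travelling waves}\label{sec::stability}
We first fix the translation. Let $\Psi(x)$ be $x$ times a smooth, compactly supported, radial cut-off function which equals $1$ near $\overline{\Sp}$. We call a state \emph{centered} if
$$
\int(\chi-\chi_*)\Psi\,dx=0\,.
$$
For $\chi=\chi_*$, the map $a\mapsto\int\chi(x)\Psi(x-a)\,dx-\int\chi_*\Psi\,dx$ equals $-|\Sp|a$ in a small fixed ball. For general $\chi$ it differs from this linear map by $O(|\Op\triangle\Sp|)$ in $C^1$. If $\mD(v)$ is small, we apply this to a translate of $v$ which is close to $v_*$. We find a unique $a=a(v)$ such that the translate $v^\circ$ of $v$ by $-a$ is centered and close to $v_*$. Moreover $\delta(v^\circ)\to0$ as $\mD(v)\to0$, by \eqref{compare}. Along a classical solution $a$ is a $C^1$ function of time, by the implicit function theorem.

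\begin{theorem}\label{criterion}
Let $v_*$ be a travelling wave as in Section \ref{sec::notation}. Suppose that $\hQ(h,\varphi)>0$ for every $(h,\varphi)\in\mH$ with $\int_\Sigma h\,dS=0$ which is not a translation mode. Then there are $\delta_0,\Lambda>0$ such that every centered state with $\delta(v)\le\delta_0$ satisfies
\begin{equation}\label{coercive}
\delta(v)^2\le\Lambda\Big[\mL(v)-\mL(v_*)+\Lambda\big(P(v)-P(v_*)\big)^2+\Lambda\big(|\Op|-|\Sp|\big)^2\Big]\,,
\end{equation}
and the conclusion of Theorem \ref{main} holds for $v_*$.
\end{theorem}
\begin{proof}
If no such constants exist, there are centered states $v_j$ with $0<\delta_j\le1/j$ which violate \eqref{coercive} for $\Lambda=j$. Since $\mL(v_j)-\mL(v_*)\ge-C\delta_j^2$, they satisfy \eqref{hyp}. By Proposition \ref{limit} and the hypothesis, their limit is a nonzero translation mode, so $h=a\cdot\nu$ with $a\ne0$. On the other hand, the centering and \eqref{conv} give
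$$
0=\int_\Sigma h\,x\,dS=|\Sp|\,a\,.
$$
This contradiction proves \eqref{coercive}.

Let $v(t)$ be a solution as in Theorem \ref{main}. Then $\tilde v(t)=(\Op(t),2\pi u(t)/\kappa)$ is a state. Its volume and impulse are constant in time, and its energy differs from the constant $E(v(t))$ by at most $C\eta$. By \eqref{compare}, $\delta(\tilde v(0))^2\le C\eta$. The bracket in \eqref{coercive} is invariant under translations. By \eqref{upper}, its value at $\tilde v(t)$ is thus at most $C\eta$ for all $t$.

Fix $\eta_1>0$ so that $\mD(v)\le\eta_1$ implies $\delta(v^\circ)\le\delta_0$. Whenever $\mD(\tilde v(t))\le\eta_1$, the estimates \eqref{coercive} and \eqref{compare} yield
$$
\delta(\tilde v(t)^\circ)^2\le C\eta\,,\qquad\mD(\tilde v(t))\le C\eta^{1/4}\,.
$$
For small $\eta_0$ the last bound is less than $\eta_1$. As $\mD(\tilde v(t))$ is continuous in $t$ and initially less than $\eta_1$, the bound holds on all of $[0,T)$. Finally $\dist(v(t),\tilde v(t))\le C\eta$.
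\end{proof}

\begin{remark}
For $\kappa=2\pi$ the proof gives the Lipschitz estimate $\delta(v(t)^\circ)\le C\delta(v(0))$. The exponent $1/4$ arises only from the conversion \eqref{compare}.
\end{remark}

\section{The second variation for thin rings}\label{sec::ring}
\subsection{Translations and azimuthal modes}
\begin{lemma}\label{kernel}
If $F$ is a translation mode, then $Q(F,\cdot)=0$ and $\ell(F)=0$.
\end{lemma}
\begin{proof}
Let $h=a\cdot\nu$ and $\varphi=-a\cdot u_*$, which is harmonic. We must show that
$$
\partial_\nu\varphi=\div_\Sigma(hw)\,,\qquad-\sigma\Delta_\Sigma h+qh-w\cdot\nabla\varphi=0\qquad\text{on }\Sigma\,.
$$
Since $\nabla w$ is symmetric and trace-free, and $w\cdot\nu=0$, both sides of the first identity equal $\Pi(a,w)-h\,\nu\cdot\partial_\nu w$. The second follows from $\Delta_\Sigma h+|\Pi|^2h=a\cdot\nabla_\Sigma H$ and from \eqref{gradw}, which gives $-w\cdot\nabla\varphi=\sigma a\cdot\nabla_\Sigma H-\Pi(w,w)h$. Lastly, $\ell(F)=-(a\times e)\cdot\int_\Sigma w\times\nu\,dS=0$, because $\curl w=0$.
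\end{proof}

From now on $v_*$ is the ring of radius $R$, and $(r,\theta,x_3)$ are cylindrical coordinates. For an axisymmetric pair $F=(h,\varphi)$ and an integer $m\ge1$, put
$$
{\mathcal A}(F)=\frac12\int_\Sm\frac{\varphi^2}{r^2}\,dx+\frac\sigma2\int_\Sigma\frac{h^2}{r^2}\,dS\,,\qquad Q_m(F)=Q(F)+m^2{\mathcal A}(F)\,.
$$
Because $w$ has no swirl, the Fourier modes in $\theta$ are orthogonal for $Q$, and
$$
Q(F\cos m\theta)=Q(F\sin m\theta)=\tfrac12Q_m(F)\,.
$$
The functional $\ell$ vanishes on all modes with $m\ge1$.

\subsection{The limit of a straight core}
Let $\alpha$ be the polar angle about $(R,0)$ in the $(r,x_3)$ half-plane. As $R\to\infty$, the mean curvature of $\Sigma$ tends to $1$ in $C^1$. By \eqref{steady}, the oscillation and the derivative of $|w|^2$ on $\Sigma$ tend to zero. The circulation of $w$ round the cross-section is $2\pi$, and the length of this curve tends to $2\pi$. Hence $|w|\to1$ in $C^1(\Sigma)$. After a reflection in $x_3$ if necessary, we have on $\Sigma$
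\begin{equation}\label{thin}
(w_r,w_3)\to(-\sin\alpha,\cos\alpha)\ \text{ in }C^1\,,\qquad q\to1-\sigma\ \text{ uniformly}\,.
\end{equation}
The limiting forms act on functions $h$ on the unit circle and $\varphi$ on the exterior $D$ of the unit disc:
\begin{align*}
Q_\infty&=\frac12\int_D|\nabla\varphi|^2+\int_0^{2\pi}\Big(\varphi h'+\frac\sigma2h'^2+\frac{1-\sigma}2h^2\Big)d\alpha\,,\\
{\mathcal A}_\infty&=\frac12\int_D\varphi^2+\frac\sigma2\int_0^{2\pi}h^2d\alpha\,,\qquad
\ell_\infty=\int_0^{2\pi}(h\cos\alpha+\varphi\sin\alpha)\,d\alpha\,.
\end{align*}
Let $\hat h_l$ and $\hat\varphi_l$ be the Fourier coefficients of $h$ and of the trace of $\varphi$. We have $\int_D|\nabla\varphi|^2\ge2\pi\sum|l||\hat\varphi_l|^2$, with equality only for the bounded harmonic extension. Completing the square gives
\begin{equation}\label{fourier}
Q_\infty\ge\pi\sum_{l\in\bbZ}\Big[|l|\,\big|\hat h_l-i\operatorname{sgn}(l)\hat\varphi_l\big|^2+(|l|-1)\big(\sigma(|l|+1)-1\big)|\hat h_l|^2\Big]\,.
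\end{equation}
The coefficient of $|\hat h_l|^2$ is positive for $|l|\ge2$ when $\mu<3$, it vanishes for $|l|=1$, and it equals $\sigma(\mu-1)$ for $l=0$. This is the origin of the range $1<\mu<3$.

\begin{lemma}\label{modes}
Let $0<\mu<3$. For $R$ large, every nonzero axisymmetric pair $F=(h,\varphi)\in\mH$ has the following properties.
\begin{itemize}
\item[(a)] If $\int_\Sigma h\nu_3\,dS=0$, and if either $\mu>1$ or $\int_\Sigma h\,dS=0$, then $\hQ(F)>0$.
\item[(b)] Let $\mu<1$, $k=\sqrt{(1-\mu)/2}$ and $m=\lfloor kR\rfloor$. Then $Q_{2m}(F)>0$. If $\int_\Sigma h\,dS=0$, then $Q_m(F)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that one of these statements fails along a sequence $R\to\infty$. Let $m'$ be $0$, $2m$ or $m$, according to the case, and let $K=\lim m'/R$. Normalize $F$ by
$$
\frac1{2\pi R}\Big[\int_\Sm\Big(|\nabla\varphi|^2+\frac{m'^2}{r^2}\varphi^2\Big)dx+\int_\Sigma\big(|\nabla_\Sigma h|^2+h^2\big)dS\Big]=1\,.
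$$
In case (a), subtract from $\varphi$ its mean on $\Sigma$; this changes none of the integrals in $\hQ$. Identify the cross-sections of the core with the unit disc by diffeomorphisms which tend smoothly to the identity, and note that $r/R\to1$ on bounded sets. Along a subsequence, $h$ converges weakly in $H^1$ and $\varphi$ converges weakly in $H^1$ on bounded subsets of $D$. Both $h$ and the trace of $\varphi$ converge strongly in $L^2$ of the circle.

By \eqref{thin}, the quantities $\int_\Sigma\varphi\div_\Sigma(hw)\,dS$, $\int_\Sigma qh^2dS$ and $\ell$, divided by $2\pi R$, converge to the corresponding planar ones. The remaining terms are nonnegative and lower semicontinuous. The limit is not zero, since otherwise the normalization would make the quadratic form positive for large $R$. As $|\Sp|/R\to2\pi^2$, the limit satisfies
$$
Q_\infty+\frac{\ell_\infty^2}{2\pi\rho^+}\le0\quad\text{in case (a)}\,,\qquad Q_\infty+K^2{\mathcal A}_\infty\le0\quad\text{in case (b)}\,.
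$$

In case (a), \eqref{fourier} shows that $Q_\infty=\ell_\infty=0$ and that, on the circle,
$$
h=a_1\cos\alpha+a_2\sin\alpha\,,\qquad\varphi=a_1\sin\alpha-a_2\cos\alpha\,,
$$
with $\varphi$ bounded and harmonic in $D$. Then $\ell_\infty=2\pi a_1$ and $0=\int h\sin\alpha\,d\alpha=\pi a_2$. So the limit is zero, a contradiction.

In case (b), ${\mathcal A}_\infty>0$. By \eqref{fourier}, $Q_\infty\ge-(1-\mu){\mathcal A}_\infty$ always, and $Q_\infty\ge0$ if $\hat h_0=0$. For $m'=2m$ we have $K^2=2(1-\mu)$, and for $m'=m$ we have $\hat h_0=0$ and $K>0$. Both cases are impossible.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $1<\mu<3$. By Lemmas \ref{kernel} and \ref{modes}(a), $\hQ\ge0$ on axisymmetric pairs, with equality only for the axial translation modes.

The modes with $m\ge1$ need no further asymptotics. We argue by monotonicity in $m$, as is done for the ground states of nonlinear Schr\"odinger equations \cite{We}. The horizontal translation modes are spanned by $F_1\cos\theta$ and $F_1\sin\theta$, where $F_1=(\nu_r,-u_{*r})$. By Lemma \ref{kernel}, $Q_1(F_1,\cdot)=0$. Suppose that $Q_1(F)\le0$ for some $F$ which is not a multiple of $F_1$. Then $Q_1\le0$ on the plane spanned by $F$ and $F_1$. This plane contains a nonzero axisymmetric pair $F'$ with $\ell(F')=0$, and for this pair
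$$
\hQ(F')=Q_1(F')-{\mathcal A}(F')<0\,,
$$
which is impossible. Hence $Q_1\ge0$, with equality only on the multiples of $F_1$. For $m\ge2$, the form $Q_m=Q_1+(m^2-1){\mathcal A}$ is then strictly positive.

Summing over the Fourier modes, we see that $\hQ>0$ on $\mH$ except on the translation modes. Theorem \ref{criterion} now applies. \qed

\section{Instability for small Weber number}\label{sec::instability}
Let $\mu<1$, let $k$ and $m$ be as in Lemma \ref{modes}(b), and take $R$ large; in particular $m\ge2$. We call a state or a pair \emph{symmetric} if it is invariant under $\theta\mapsto\theta+2\pi/m$ and $\theta\mapsto-\theta$. Put
$$
Y=W\times\nabla\big(\zeta(d)\sin m\theta\big)\,,\qquad S=\tfrac12(\nabla Y+\nabla Y^T)\,.
$$
The field $Y$ is symmetric and compactly supported, with $\div Y=0$ and $Y\cdot W=0$. It changes sign under rotation by $\pi/m$. Its normal trace on $\Sigma$ is $h_0=\pm(m/r)|w|\cos m\theta$. For $F_0=(h_0,0)$, \eqref{thin} gives
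\begin{equation}\label{negative}
\lim_{R\to\infty}\frac{Q(F_0)}{2\pi R}=\frac\pi2\,\sigma k^2(k^2+\mu-1)<0\,.
\end{equation}
We fix $R$ so that $Q(F_0)<0$.

\subsection{A Lyapunov functional}
For a state $v$, write $\tilde u=u-ce$ and define
$$
A(v)=\int\rho\,\tilde u\cdot Y\,dx\,,\qquad
\mS(v)=\int\rho\,S\tilde u\cdot\tilde u\,dx+\sigma\int_\Gamma Sn\cdot n\,dS\,.
$$
By symmetry, $A(v_*)$, $\mS(v_*)$ and $\int_\Sm w\cdot\partial_3Y\,dx$ all vanish. In particular $|A(v)|\le C\delta(v)$.

\begin{lemma}\label{virial}
Under the convergence \eqref{conv}, $\mS(v_j)/\delta_j\to-2Q(F_0,(h,\varphi))$.
\end{lemma}
\begin{proof}
Let $Z=2S\xi-(S\xi\cdot\xi)\xi$. On $\Gamma$ we have $Sn\cdot n=Z\cdot n+O(1-\xi\cdot n)$. Therefore
\begin{equation}\label{surf}
\int_\Gamma Sn\cdot n\,dS-\int_\Sigma S\nu\cdot\nu\,dS=\int(\chi-\chi_*)\div Z\,dx+O(\delta^2)\,,
\end{equation}
and $\mS(v_j)/\delta_j$ tends to
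\begin{equation}\label{Slim}
\int_\Sigma h\,(\sigma\div Z-Sw\cdot w)\,dS+2\int_\Sm Sw\cdot\nabla\varphi\,dx\,.
\end{equation}
To identify $\div Z$ on $\Sigma$, note that $\int_\Gamma Sn\cdot n\,dS=-\int_\Gamma H\,Y\cdot n\,dS$. Apply \eqref{surf} to the normal graph of $\epsilon h$, with $h$ smooth, and differentiate at $\epsilon=0$. The variation of the mean curvature is $-\Delta_\Sigma h-|\Pi|^2h$, so we obtain
$$
\div Z=\Delta_\Sigma h_0+|\Pi|^2h_0-Y\cdot\nabla_\Sigma H\qquad\text{on }\Sigma\,.
$$
Since $Y\cdot w=0$, \eqref{gradw} gives
$$
-Sw\cdot w=Y\cdot\nabla_ww=\sigma Y\cdot\nabla_\Sigma H-\Pi(w,w)h_0\qquad\text{on }\Sigma\,.
$$
For the same reason, and since $\nabla w$ is symmetric, $2Sw=\nabla_wY-\nabla_Yw=\curl(Y\times w)$ in $\Sm$. The normal component of this field on $\Sigma$ is $\div_\Sigma(h_0w)$. Thus \eqref{Slim} equals
$$
\int_\Sigma\big[h(\sigma\Delta_\Sigma h_0-qh_0)-\varphi\div_\Sigma(h_0w)\big]dS=-2Q(F_0,(h,\varphi))\,.\qedhere
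$$
\end{proof}

\begin{lemma}\label{cone}
There are $\delta_0,\Lambda>0$ such that every symmetric centered state with $|\Op|=|\Sp|$ and $\delta(v)\le\delta_0$ satisfies
$$
\delta(v)^2\le\Lambda\Big[\mL(v)-\mL(v_*)+\Lambda\big(P(v)-P(v_*)\big)^2+\Lambda\,\mS(v)^2\Big]\,.
$$
\end{lemma}
\begin{proof}
Otherwise, as in the proof of Theorem \ref{criterion}, Proposition \ref{limit} and Lemma \ref{virial} produce a nonzero symmetric pair $F=(h,\varphi)$ with
$$
\hQ(F)\le0\,,\qquad Q(F_0,F)=0\,,\qquad\int_\Sigma h\,dS=\int_\Sigma h\,x_3\,dS=0\,.
$$
Write $F=\sum_{j\ge0}F^{(j)}\cos jm\theta$. We show that each nonzero term makes a positive contribution to $\hQ(F)$, which is a contradiction.

For $j=0$ this follows from Lemmas \ref{kernel} and \ref{modes}(a), because the condition $\int_\Sigma hx_3\,dS=0$ excludes axial translations. For $j\ge2$ it follows from $Q_{jm}\ge Q_{2m}>0$. The term with $j=1$ is $Q$-orthogonal to $F_0$. If it were nonzero with a nonpositive contribution, then by \eqref{negative} the form $Q_m$ would be nonpositive on a plane. But by Lemma \ref{modes}(b), $Q_m$ is positive on a hyperplane.
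\end{proof}

\subsection{The initial data}
Let $\Omega^+_\epsilon$ be the image of $\Sp$ under the flow of $Y$ at time $\epsilon$. It has the same volume as $\Sp$. Let $v_\epsilon'$ be the state with this core, with $u=ce$ inside and $u=ce+W$ outside. For this state $z=g=0$, and its interface is a normal graph of height $\epsilon h_0+O(\epsilon^2)$. The identity \eqref{Lexp} is then exact, and gives
$$
\mL(v_\epsilon')-\mL(v_*)=\epsilon^2Q(F_0)+O(\epsilon^3)\,.
$$
Let $\psi_\epsilon$ be the decaying solution of the exterior Neumann problem
$$
\Delta\psi_\epsilon=-\div W\ \text{ in }\Omega_\epsilon^-\,,\qquad\partial_n\psi_\epsilon=-W\cdot n\ \text{ on }\Gamma_\epsilon\,.
$$
The total flux is zero, so $\psi_\epsilon=O(|x|^{-2})$. Define $v_\epsilon$ by adding $\nabla\psi_\epsilon$ to the ambient velocity of $v_\epsilon'$. Then $v_\epsilon$ is symmetric, satisfies (\ref{Euler}b) and (\ref{Euler}d), depends smoothly on $\epsilon$, and equals $v_*$ at $\epsilon=0$. An integration by parts shows that
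$$
\mL(v_\epsilon)=\mL(v'_\epsilon)-\frac12\int_{\Omega^-_\epsilon}|\nabla\psi_\epsilon|^2dx\,.
$$
Rotation by $\pi/m$ carries $v_\epsilon$ to $v_{-\epsilon}$, so $P(v_\epsilon)-P(v_*)=O(\epsilon^2)$. For small $\epsilon>0$ we therefore have
\begin{equation}\label{below}
\mL(v_\epsilon)-\mL(v_*)+\Lambda\big(P(v_\epsilon)-P(v_*)\big)^2\le-\epsilon^2/C\,.
\end{equation}

\subsection{Proof of Theorem \ref{unstable}}
Let $v(t)$ be the smooth solution with data $v_\epsilon$; it exists for a short time and is unique \cite{SZ2}, so it is symmetric. Suppose that it exists on $[0,T]$ with $\mD(v(t))\le\eta_0$, where $\eta_0$ is small and independent of $\epsilon$. By symmetry, the shift $a(t)$ of Section \ref{sec::stability} is parallel to $e$. In what follows, all quantities are evaluated at the centered state $v(t)^\circ$.

The inequality \eqref{below} is preserved in time. By \eqref{upper} and Lemma \ref{cone},
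$$
\epsilon\le C\delta\,,\qquad\delta\le\Lambda|\mS|\,.
$$
Differentiating the centering condition gives $\int\chi\,(u-\dot a)\cdot\nabla\Psi\,dx=0$. Since $\int\chi\nabla\Psi\,dx$ is close to $|\Sp|I$, it follows that $|\dot a-ce|\le C\delta$. We test (\ref{Euler}a) against the divergence-free field $Y(x-a(t))$ and use (\ref{Euler}c) and (\ref{Euler}d). The result is
$$
\frac{dA}{dt}=\mS+(c-\dot a_3)\int\rho\,\tilde u\cdot\partial_3Y\,dx=\mS+O(\delta^2)\,,
$$
because the last integral vanishes at $v_*$ and is therefore $O(\delta)$. For $\eta_0$ small we conclude that
$$
\Big|\frac{dA}{dt}\Big|\ge\frac\delta{2\Lambda}\ge\frac1C\,\big(|A|+\epsilon\big)\,.
$$
The derivative is continuous and does not vanish, so $A$ is monotone. As $|A|\le C$, integration gives $T\le C|\log\epsilon|$. \qed

\begin{thebibliography}{99}
\bibitem{AFM} E. Acerbi, N. Fusco and M. Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys. 322 (2013), 515--557.
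\bibitem{AH} M. Aiki and M. Higaki, \emph{An Arnold-type stability analysis of vortex filaments}, arXiv:2610.29353.
\bibitem{Am} D. M. Ambrose, \emph{Well-posedness of vortex sheets with surface tension}, SIAM J. Math. Anal. 35 (2003), 211--244.
\bibitem{AM} D. M. Ambrose and N. Masmoudi, \emph{Well-posedness of 3D vortex sheets with surface tension}, Commun. Math. Sci. 5 (2007), 391--430.
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{Be} T. B. Benjamin, \emph{The alliance of practical and analytical insights into the nonlinear problems of fluid mechanics}, Lecture Notes in Math. 503, Springer, 1976, 8--29.
\bibitem{BM} M. Bonacini and M. Morini, \emph{Stable regular critical points of the Mumford-Shah functional are local minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 533--570.
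\bibitem{Bu} B. Buffoni, \emph{Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation}, Arch. Ration. Mech. Anal. 173 (2004), 25--68.
\bibitem{Cao} D. Cao, S. Lai, G. Qin, W. Zhan and C. Zou, \emph{Uniqueness and stability of steady vortex rings for 3D incompressible Euler equation}, preprint, 2022.
\bibitem{CCS} C. H. A. Cheng, D. Coutand and S. Shkoller, \emph{On the motion of vortex sheets with surface tension in three-dimensional Euler equations with vorticity}, Comm. Pure Appl. Math. 61 (2008), 1715--1752.
\bibitem{CM} D. Chiron and M. Mari\c{s}, \emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity}, Arch. Ration. Mech. Anal. 226 (2017), 143--242.
\bibitem{Ch} K. Choi, \emph{Stability of Hill's spherical vortex}, Comm. Pure Appl. Math. 77 (2024), 52--138.
\bibitem{Co} D. Coutand, \emph{Finite-time singularity formation for incompressible Euler moving interfaces in the plane}, Arch. Ration. Mech. Anal. 232 (2019), 337--387.
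\bibitem{DCL} E. De Giorgi, M. Carriero and A. Leaci, \emph{Existence theorem for a minimum problem with free discontinuity set}, Arch. Ration. Mech. Anal. 108 (1989), 195--218.
\bibitem{FiHe} J. Fischer and S. Hensel, \emph{Weak-strong uniqueness for the Navier-Stokes equation for two fluids with surface tension}, Arch. Ration. Mech. Anal. 236 (2020), 967--1087.
\bibitem{FH} Y. Fukumoto and Y. Hattori, \emph{Curvature instability of a vortex ring}, J. Fluid Mech. 526 (2005), 77--115.
\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, I}, J. Funct. Anal. 74 (1987), 160--197.
\bibitem{GJZ} D. Guo, I.-J. Jeong and L. Zhao, \emph{Global dynamics of a single vortex ring}, arXiv:2602.20131.
\bibitem{HS} Y. Han and C. Seis, \emph{Non-existence of thick bubble rings at low Weber numbers}, arXiv:2603.24217.
\bibitem{JS} R. L. Jerrard and D. Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015), 1487--1515.
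\bibitem{Ke} Lord Kelvin, \emph{Vibrations of a columnar vortex}, Phil. Mag. 10 (1880), 155--168.
\bibitem{MNS} D. Meyer, L. Niebel and C. Seis, \emph{Steady bubbles and drops in inviscid fluids}, arXiv:2503.05503.
\bibitem{MS} D. Meyer and C. Seis, \emph{Steady ring-shaped vortex sheets}, arXiv:2409.08220.
\bibitem{Mi} A. Mielke, \emph{On the energetic stability of solitary water waves}, Phil. Trans. R. Soc. Lond. A 360 (2002), 2337--2358.
\bibitem{Pe} T. J. Pedley, \emph{The toroidal bubble}, J. Fluid Mech. 32 (1968), 97--112.
\bibitem{Po} H. C. Pocklington, \emph{The complete system of the periods of a hollow vortex ring}, Phil. Trans. R. Soc. Lond. A 186 (1895), 603--619.
\bibitem{Pon} J. Ponstein, \emph{Instability of rotating cylindrical jets}, Appl. Sci. Res. A 8 (1959), 425--456.
\bibitem{Ro} P. Rouchon, \emph{On the Arnol'd stability criterion for steady-state flows of an ideal fluid}, Eur. J. Mech. B Fluids 10 (1991), 651--661.
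\bibitem{SZ1} J. Shatah and C. Zeng, \emph{A priori estimates for fluid interface problems}, Comm. Pure Appl. Math. 61 (2008), 848--876.
\bibitem{SZ2} J. Shatah and C. Zeng, \emph{Local well-posedness for fluid interface problems}, Arch. Ration. Mech. Anal. 199 (2011), 653--705.
\bibitem{VWW} K. Varholm, E. Wahl\'en and S. Walsh, \emph{On the stability of solitary water waves with a point vortex}, Comm. Pure Appl. Math. 73 (2020), 2634--2684.
\bibitem{WC} R. Wegmann and D. Crowdy, \emph{Shapes of two-dimensional bubbles deformed by circulation}, Nonlinearity 13 (2000), 2131--2141.
\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.
\bibitem{WT} S. E. Widnall and C.-Y. Tsai, \emph{The instability of the thin vortex ring of constant vorticity}, Phil. Trans. R. Soc. Lond. A 287 (1977), 273--305.
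\end{thebibliography}

\end{document}
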